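# Smoothness in space and sharp regularity in time for free boundaries in the nonlocal parabolic obstacle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the free boundary near regular points in the obstacle problem for $\partial_t+(-\Delta)^s$, $\frac12\le s<1$, and for more general stable operators. We prove that it is always $C^\infty$ in space. It is $C^\infty$ in space-time if it is compact and has no singular point at the same time. Without this condition space-time smoothness is false, and we determine the sharp Hölder threshold, which is $5/2$ for $s>\frac12$.

## 1. Introduction

Let $\frac12\le s<1$ and
$$Lv(x)=\mathrm{p.v.}\int_{\mathbb R^n}(v(x)-v(x+\xi))K(\xi)\,d\xi,\qquad P=\partial_t+L .$$
The kernel $K$ is even, positive, smooth away from $0$, and homogeneous of degree $-n-2s$. Let $A$ be the Fourier symbol of $L$. The obstacle problem
$$\min\{PU,\;U-\varphi\}=0\ \text{ in }\mathbb R^n\times(0,\infty),\qquad U(\cdot,0)=\varphi\in C_b^\infty(\mathbb R^n),\tag{1.1}$$
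models American options on assets with jumps.

Put $w=U-\varphi$ and $f=-L\varphi$. It is known that (1.1) has a comparison principle and that $w_t\ge0$ and $w_{tt}\ge-C$ [CF, BFR, ACM, FRS]. On intervals $I\Subset(0,\infty)$ we also have [FRS, Cor. 1.6, 1.7]
$$w\in C_b^1(\mathbb R^n\times I),\quad w\ge0,\quad Pw=f\ \text{ in }\Omega=\{w>0\},\quad f\in C_b^\infty(\mathbb R^n\times I).\tag{1.2}$$
Write $\Gamma=\partial\Omega$, $y=(x',t)$ and $\mathcal C_r=B_r\times(-r^{2s},r^{2s})$.

**Definition.** A point $p\in\Gamma$ is *regular* if, after a rotation in $x$, we have $\Omega=\{x_n>g(y)\}$ near $p$ with $g\in C^{1,\alpha_0}$ for some $\alpha_0>0$, and
$$\limsup_{r\to0}\ r^{-1-\beta(p)}\sup_{p+\mathcal C_r}w>0.$$
Here $\beta=s$ if $s>\frac12$. If $s=\frac12$, then $\beta\in(0,1)$ is defined by $A(e)\cot\pi\beta=g_t$, where $e=(-\nabla_{x'}g,1)$.

### Previous results

For (1.1), with $s>\frac12$ or $L=\sqrt{-\Delta}$, the following dichotomy holds:
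$$\text{each }p\in\Gamma\text{ is regular, or else }\sup_{p+\mathcal C_r}w=O(r^{2-\varepsilon})\text{ for all }\varepsilon>0.\tag{1.3}$$
It is due to Barrios, Figalli and Ros-Oton [BFR] for $(-\Delta)^s$ with $s>\frac12$, and to Figalli, Ros-Oton and Serra [FRS, Cor. 1.3, 1.4] in the other cases.

To my knowledge, the best higher regularity result is that of Kukuljan [K1]. For $s>\frac12$ he proved that $\Gamma$ is $C^{2,\alpha}$ near regular points for some $\alpha>0$, and he left $C^\infty$ regularity as an open problem. For $s=\frac12$ I know of nothing beyond $C^{1,\alpha}$.

In the stationary problem, regular free boundaries are smooth ([AR], see also [BRW]). With a drift term, smoothness was known for irrational $s>\frac12$ [K2]. For the critical drift, $s=\frac12$, the known regularity was $C^{1,\alpha}$ [FR2].

### New results

**Theorem A.** *Assume (1.2). Near every regular point, $g$ is $C^\infty$ in $x'$, with bounds uniform in $t$.*

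**Theorem B.** *Assume (1.2). Suppose that $\Gamma\cap\{|t-t_0|\le\tau\}$ is compact for some $\tau>0$, and that all points of $\Gamma\cap\{t=t_0\}$ are regular. Then $\Gamma$ is a $C^\infty$ hypersurface of space-time near time $t_0$.*

**Theorem C.** *For a regular point $p$ of (1.1), let $\nu_*=3-\beta(p)/(2s)$. Thus $\nu_*=5/2$ when $s>\frac12$.*

*(a) For every $\nu<\nu_*$, the free boundary is $C^\nu$ in space-time near $p$.*

*(b) For $L=(-\Delta)^s$, every $s\in[\frac12,1)$ and every $n$, there are an obstacle $\varphi\in C_b^\infty$ and a regular point near which the free boundary is not $C^\nu$ for any $\nu>\nu_*$.*

Applying Theorem A to $w(x+bt)$ settles the stationary problem with drift.

**Corollary.** *For all $s\in[\frac12,1)$, $b\in\mathbb R^n$ and $\varphi\in C_b^\infty$, the free boundary of a $C_b^1$ solution of $\min\{LU+b\cdot\nabla U,\,U-\varphi\}=0$ is $C^\infty$ near regular points.*

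We do not treat the endpoint $\nu=\nu_*$, or the range $s<\frac12$, which behaves differently [RT].

### Method

The starting point is an idea of De Silva and Savin [DS]. They replace the model profile $x_n$ by an actual positive solution $u$ and work with multiples of $u$. The operator then produces only a commutator, and the regularity of the boundary drops out.

We take $u=\partial_nw$. Where [DS] multiplies $u$ by polynomials, we multiply it by finite differences of the level sets of $w$, and by powers of $w$, which serve as barriers. This avoids higher order expansions in the distance to $\Gamma$, which is why rational $s$ and the variable exponent at $s=\frac12$ cause no difficulty.

Level-set coordinates go back to the hodograph method [KN]. Section 4 is a discrete form of Bony's paralinearization and Alinhac's good unknown [Bo, Al]. Section 2 follows the blow-up method of [RS].

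Throughout, $D$ denotes spatial derivatives and $\nabla$ the gradient in $z=(x,t)$. We use the standard interior estimate (see [FR1]): if $(P+b\cdot D)v=F$ in $\mathcal C_2$, $|v|\le(1+|x|)^\mu$ with $\mu<2s$, and all $D^lF$ are bounded, then all $D^lv$ and $D^lv_t$ are bounded in $\mathcal C_1$.

## 2. The leading term at regular points

Let $0$ be a regular point and set $d=x_n-g(y)$. For $p\in\Gamma$ near $0$, let $\ell_p$ be the affine function tangent to $d$ at $p$. The map
$$T_{p,r}(x,t)=p+(rx+r^{2s}t\,g_t(p)e_n,\ r^{2s}t)$$
turns $\ell_p$ into $r\,e\cdot x$. It turns $P$ into $r^{-2s}P_\kappa$, where $P_\kappa=P-\kappa\partial_n$ and $\kappa=r^{2s-1}g_t(p)$.

For $e\cdot x>0$ and $0<\operatorname{Re}q<2s$, the classical formula for the fractional Laplacian of a power gives
$$P_\kappa(e\cdot x)_+^q=\mathfrak m(q)(e\cdot x)^{q-2s}-\mathbf 1_{s>1/2}\,\kappa q\,(e\cdot x)^{q-1},\tag{2.1}$$
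$$\mathfrak m(q)=\tfrac{A(e)}\pi\,\Gamma(1+q)\Gamma(2s-q)\sin\pi(s-q)-\mathbf 1_{s=1/2}\,g_t\,q .$$
For $s=\frac12$ this reads $\mathfrak m(q)=q(A(e)\cot\pi q-g_t)$. In all cases the only zero of $\mathfrak m$ in the strip is a simple zero at $\beta$. Moreover $\mathfrak m>0$ on $(0,\beta)$, and $|\mathfrak m|\to\infty$ as $|\operatorname{Im}q|\to\infty$.

**Proposition 2.1.** *Let $v$ be a component of $\nabla w$. There are $\gamma>0$ and bounded numbers $c(p)$ such that, for $p\in\Gamma$ near $0$ and small $r$,*
$$|v-c(p)(\ell_p)_+^{\beta(p)}|\le Cr^{\beta(p)+\gamma}\quad\text{in }p+\mathcal C_r .$$

*Proof.* Choose $\delta,\gamma>0$ such that, uniformly near $0$,
$$\delta<\beta,\qquad \beta+\gamma<\min(2\delta,2s),\qquad\gamma<\alpha_0\delta,$$
and also $\gamma<2s-1$ if $s>\frac12$.

*Step 1: a barrier.* Fix $R\ge1$, $|b|\le1$ and $a\ge0$. If $s>\frac12$, assume that $\kappa$ is small depending on $R$. Let $V$ be continuous, with $|V|\le C(1+|x|)^{\beta+\gamma}$ for $|t|\le(2R)^{2s}$. Suppose that in $\mathcal C_{2R}$
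$$|V|\le a\ \text{ on }\{e\cdot x\le b\},\qquad |P_\kappa V|\le C(e\cdot x-b)^{\delta-2s}\ \text{ on }\{|V|>a\}.$$
Then
$$|V|\le a+C_R(e\cdot x-b)_+^\delta\quad\text{in }\mathcal C_R.\tag{2.2}$$
To see this, cut $V$ off outside $B_{3R}$, which changes $P_\kappa V$ by a bounded amount. Compare $\pm V$ with $a+C_1\zeta+C_2(e\cdot x-b)_+^\delta$, where $\zeta\ge0$ is smooth, vanishes in $\mathcal C_R$ and equals $1$ outside $\mathcal C_{2R}$. For $C_2\gg C_1\gg1$, (2.1) excludes a positive maximum of the difference.

*Step 2: a Liouville theorem.* Let $\kappa=0$ if $s>\frac12$, and $\kappa=g_t(p)$ otherwise, so that $P_\kappa$ is scale invariant. Suppose that $V$ is continuous, vanishes for $e\cdot x\le0$, solves $P_\kappa V=0$ for $e\cdot x>0$, and is $O(R^{\beta+\gamma})$ in $\mathcal C_R$ for $R\ge1$. We claim that $V=c(e\cdot x)_+^\beta$.

Scaling (2.2) gives $|V|\le CR^{\beta+\gamma-\delta}(e\cdot x)_+^\delta$ in $\mathcal C_R$. By this bound and interior estimates, an increment of $V$ along a fixed space-time vector parallel to the boundary is $O(R^{\beta+\gamma-\delta})$ in $\mathcal C_R$. By (2.2) again, the increment is at most $CR^{\beta+\gamma-2\delta}(e\cdot x)_+^\delta$. Letting $R\to\infty$ shows that it vanishes. Thus $V$ depends only on $\tau=e\cdot x$, and $|(\tau\partial_\tau)^lV|\le C_l(\tau^\delta+\tau^{\beta+\gamma})$.

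The operator $\tau^{2s}P_\kappa$ is the Mellin multiplier $\mathfrak m$. Split $V=V_0+V_1$ with a smooth cutoff, so that $V_0$ is supported in $[0,2]$ and $V_1$ in $[1,\infty)$. The function
$$H=\tau^{2s}P_\kappa V_0=-\tau^{2s}P_\kappa V_1$$
is $O(\tau^{2s})$ at $0$ and $O(\tau^{-1})$ at $\infty$, and so are all $(\tau\partial_\tau)^lH$. Hence $\hat H(q)=\int_0^\infty H\tau^{-q-1}d\tau$ is holomorphic and rapidly decreasing in $0<\operatorname{Re}q<2s$. Mellin inversion expresses $V_0$ and $-V_1$ as integrals of $\tau^q\hat H/\mathfrak m$ over vertical lines to the left and to the right of $\beta$. The residue theorem gives $V=c\tau^\beta$.

*Step 3: blow-up.* Fix a small $\bar r$, and for $r\le\bar r$ put
$$\mathcal E(p,r)=r^{-\beta-\gamma}\min_c\|v-c(\ell_p)_+^\beta\|_{L^\infty(T_{p,r}\mathcal C_1)}.$$
It suffices to bound $\mathcal E$. Indeed, the minimizers at scales $r$ and $r/2$ then differ by $O(r^\gamma)$, so they converge to the required $c(p)$.

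If $\mathcal E$ is unbounded, choose $p_j$ and $r_j\to0$ with $E_j=\mathcal E(p_j,r_j)\to\infty$ and $\mathcal E(p_j,r)\le2E_j$ for $r\ge r_j$. Let $c_j$ be the corresponding minimizers, and set
$$V_j=\frac{(v-c_j(\ell_{p_j})_+^\beta)\circ T_{p_j,r_j}}{E_jr_j^{\beta+\gamma}},\qquad \tilde V_j=\frac{v\circ T_{p_j,r_j}}{E_jr_j^\beta}.$$
Summing over dyadic scales gives $|c_j|\le CE_j$. It also gives $|V_j|+|\tilde V_j|\le C(R+|x|)^{\beta+\gamma}$ for $|t|\le R^{2s}$ and $1\le R\le\bar r/r_j$.

Fix $R$. In $\mathcal C_{4R}$ the rescaled free boundary lies in $\{|e\cdot x|\le b_j\}$, where $b_j=C_Rr_j^{\alpha_0}$. Step 1, with $b=-b_j$, gives $|\tilde V_j|\le C_Rb_j^\delta$ on $\mathcal C_{2R}\cap\{e\cdot x\le b_j\}$. So $|V_j|\le C_Rr_j^{\alpha_0\delta-\gamma}\to0$ on that set.

For $e\cdot x>b_j$, (2.1) gives $|P_\kappa V_j|\le o(1)(e\cdot x)^{\delta-2s}$. Step 1 now yields $|V_j|\le o(1)+C_R(e\cdot x)_+^\delta$ in $\mathcal C_R$. By interior estimates, a subsequence converges locally uniformly to a function as in Step 2. But the limit has distance $1$ in $L^\infty(\mathcal C_1)$ from the multiples of $(e\cdot x)_+^\beta$, a contradiction. ∎

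Comparing the expansions at two points $p,p'$ at parabolic distance $r$, both evaluated at $p+re_n$, shows that $c$ is Hölder continuous. Regard $\beta$ and the vector $c$ as functions of $y$. Proposition 2.1 and interior estimates give, in $\Omega$ near $0$,
$$\begin{gathered}\nabla w=d^\beta(c+O(d^\gamma)),\qquad w=d^{1+\beta}\Big(\frac{c_n}{1+\beta}+O(d^\gamma)\Big),\\ |D^lw|\le C_ld^{1+\beta-l},\qquad|\nabla^2w|\le Cd^{-2}.\end{gathered}\tag{2.3}$$
Since $0$ is regular, $c_n(0)>0$. Hence the regular set is open, and $u:=\partial_nw\asymp d^\beta$ near $0$.

## 3. Level sets and a comparison principle

Near $0$ the level set $\{w=\lambda\}$ is a graph $x_n=G(y,\lambda)$. Put $X(y,\lambda)=(x',G,t)$. Then $\nabla_yG=-(\nabla_yw/u)\circ X$, and $G\to g$ in $C^1$ as $\lambda\to0$.

Let $\beta_0=\beta(0)$ and $\rho=\lambda^{1/(1+\beta_0)}$. Given a small $\varepsilon>0$, choose cubes $Y_i=[-ir_1,ir_1]^n$ and $\lambda_1>0$ so small that
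$$\rho^{1+\varepsilon}\le d\circ X\le\rho^{1-\varepsilon},\qquad u\circ X=\rho^{\beta_0+O(\varepsilon)}\qquad\text{on }Y_5\times(0,\lambda_1].$$
We write $a\preceq b$ if $|a|\le C\rho^{-C'\varepsilon}b$ for small $\lambda$, with $C'$ independent of $\varepsilon$. Constants never depend on $y$, $\lambda$, or the increments and scales $h,r$ below. The number $\varepsilon$ is always chosen after all other exponents.

**Norms.** Fix one coordinate direction of $y$, either spatial or temporal, and an integer $k\ge3$. Let $\partial$ and $\Delta_h$ be the derivative and the forward difference in that direction, with $0<h\le r_1/k$. Let $\|a\|_\nu$ be the Hölder–Zygmund norm along segments in that direction, taken uniformly in the other $y$ variables, at fixed $\lambda$. Hypotheses are used on $Y_5$, derived norm bounds hold on $Y_4$, and bounds on differences hold on $Y_3$.

We use the following standard facts [Hö, Tr].

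- For each integer $j>\nu$, $\|a\|_\nu\asymp\|a\|_\infty+\sup_h h^{-\nu}\|\Delta_h^ja\|_\infty$. These norms are logarithmically convex in $\nu$, up to constants.
- For noninteger $\nu\in(1,k)$ and $\Phi\in C_b^\infty$,
$$\|ab\|_\nu\lesssim\|a\|_\nu\|b\|_\infty+\|a\|_\infty\|b\|_\nu,\qquad\|\Phi(a)\|_\nu\lesssim\|\Phi\|_{C^k}(1+\|a\|_\infty)^k(1+\|a\|_\nu).$$
Since $X$ is uniformly Lipschitz in $y$, also $\|F\circ X\|_\nu\lesssim\|F\|_{C^\nu}(1+\|G\|_\nu)$.
- A function that is uniformly $C^\nu$ in each variable separately, with $\nu\notin\mathbb N$, is locally jointly $C^\nu$.

**Initial bounds.** There is $\alpha\in(0,\alpha_0]$, independent of $\varepsilon$, such that
$$\|G-g\|_\alpha\preceq\rho,\qquad\|\nabla w\circ X\|_\alpha\preceq\rho^{\beta_0},\qquad\|\nabla_yG\|_\alpha\le C.\tag{3.1}$$
Indeed, by (2.3) each of these functions is an explicit expression in $\lambda,c(y),\beta(y)$ that satisfies the stated bound, plus an error smaller than that bound by a factor $\rho^{\gamma/2}$. This handles increments $h\ge\rho^{10}$. For $h\le\rho^{10}$, use that all three functions have Lipschitz constant $O(\rho^{-4})$.

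We will bootstrap using two properties, each required in some neighbourhood of $0$:

- $H(m)$: $\ \sup_\lambda\|G(\cdot,\lambda)\|_m<\infty$.
- $I(j)$: $\ |\partial^iD^lw|\le C_ld^{-N-l}$ for $i\le j$ and all $l$, with $N$ independent of $l$.

By (3.1), $H(1+\alpha)$ holds. In a spatial direction, $I(j)$ holds for all $j$ by (2.3).

For a spatial vector $\xi$, set
$$S(\xi)=\Delta_h^k\big[w(X(\cdot,\lambda)+\xi)\big](y),\qquad Q=\Delta_h^kG.$$
Note that $S(0)=0$. We also regard $Q$ as a function of $z\in\Omega$, through $\lambda=w(z)$.

**Lemma 3.1.** *Assume $I(j)$ with $j\le k$. There is $N$, independent of $l$ and $\varepsilon$, such that $\|G\|_j\le C\rho^{-N}$ and, for small $\lambda$,*
$$|D^lS(\xi)|+|D^lQ(X+\xi)|\le C_lh^j\rho^{-N-(1+\varepsilon)l}\qquad\text{if }|\xi|\le\rho^{1+2\varepsilon}.$$

*Proof.* The commuting coordinate fields of $(y,\log\lambda)$ are $\partial_{y_i}-(w_{y_i}/u)\partial_n$ and $\lambda\partial_\lambda=(w/u)\partial_n$. Apply the field in the chosen direction at most $j$ times to $x_n$. By $I(j)$ and (2.3), the result has spatial derivatives of order $l$ bounded by $C_ld^{-N'-l}$.

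By (2.3), each further spatial field costs a factor $d^{-1}\le\rho^{-1-\varepsilon}$, while $\lambda\partial_\lambda$ costs only a constant. These bounds are uniform in $y$, so they pass to $Q$ with a factor $h^j$. Converting back to the variables $x$ involves the terms $(w_{x_i}/w)\lambda\partial_\lambda$, and $|D^l(w_{x_i}/w)|\le C_ld^{-1-l}$. This proves the bounds for $G$ and $Q$. The bound for $S$ follows from the chain rule applied to $(D^lw)(X+\xi)$, since $|\xi|\ll d$. ∎

**Localization.** Let $\chi\in C_c^\infty(B_1)$ be radial, with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Choose $r_0<r_1$ so small that $w<\lambda_1$ within distance $2r_0$ of our piece of $\Gamma$. Put $K_0=\chi(\cdot/r_0)K$ and $K_1=K-K_0$, and let $L_0$ be the operator with kernel $K_0$. In $\Omega$,
$$w_t+L_0w+\|K_1\|_{L^1}w=F:=f+K_1*w.\tag{3.2}$$
The function $F$ is smooth in $x$. Its regularity in $t$ depends on $w$ everywhere in $\mathbb R^n$.

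Our analogue of the commutator in [DS] is
$$\begin{aligned}\mathcal Aq&=(\partial_t+L_0)(uq)-q\,(\partial_t+L_0)u\\&=uq_t+\mathrm{p.v.}\!\int\big(q(z)-q(z+\xi)\big)\,u(z+\xi)K_0(\xi)\,d\xi .\end{aligned}$$
It obeys the maximum principle and involves no values of $q$ outside $\Omega$.

**Lemma 3.2.** *Let $\sigma_0=\beta_0/5$. Let $q$ be bounded, $C^1$ in $t$ and $C^2$ in $x$, on $\{y\in Y_3,\ 0<w\le\lambda_1\}$, with $|q|\le w^{-\sigma_0}$. Suppose that $|\mathcal Aq|\le ud^{-2s}$ for $y\in Y_2$ and $w\le\lambda_2$. Then, for each $\sigma\in(0,\sigma_0]$,*
$$|q|\le Cw^{-\sigma}\quad\text{for }y\in Y_1,$$
*where $C$ depends on $\sigma$ and $\lambda_2$ but not on $q$.*

*Proof.* Let $z=p+de_n$ with $p\in\Gamma$. Put $V=uw^{-\sigma}$, extended by zero, and $\mu=\beta-\sigma(1+\beta)\in(0,\beta)$, evaluated at $p$. By (2.3), as $d\to0$,
$$V(p+dx)/V(z)-(e\cdot x)_+^\mu\to0$$
locally uniformly in $x$, and smoothly near $e_n$. Since $\beta$ is Hölder continuous, the quotient is at most $C(1+|x|)^\mu$ on the range of the kernel. The same holds for $u$, with exponent $\beta$. Also $d\,w_t/w\to-(1+\beta)g_t$. Hence, uniformly in $y$,
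$$\frac{\mathcal A(w^{-\sigma})}{ud^{-2s}w^{-\sigma}}\longrightarrow\mathfrak m(\mu)-\mathfrak m(\beta)=\mathfrak m(\mu)>0.$$

Let $\zeta(y)\in[0,1]$ be smooth, equal to $0$ on $Y_1$ and to $1$ outside $Y_2$. With $V,\mu$ now corresponding to $\sigma_0$,
$$\mathcal A(\zeta w^{-\sigma_0})-\zeta\mathcal A(w^{-\sigma_0})=V\zeta_t+\mathrm{p.v.}\!\int(\zeta(z)-\zeta(z+\xi))V(z+\xi)K_0\,d\xi .$$
This is $O\big(d^{\mu+1-2s}+\int_d^1r^{\mu-2s}dr\big)=o(d^{\beta-2s})$. So, after decreasing $\lambda_2$, the function $\Psi=w^{-\sigma}+\zeta w^{-\sigma_0}$ satisfies $\mathcal A\Psi\ge ud^{-2s}$ for $w\le\lambda_2$.

Since $q$ is bounded and $\Psi\to\infty$ at $\Gamma$, the supremum $\Lambda$ of $|q|/\Psi$ is attained. If it is attained where $\zeta=1$ or $w\ge\lambda_2$, then $\Lambda\le C$. Otherwise $\Lambda\Psi$ touches $q$ or $-q$ from above at an interior point. There $|\mathcal Aq|\ge\Lambda\mathcal A\Psi$, so $\Lambda\le1$. ∎

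## 4. The bootstrap

Decrease $\alpha$ so that it is irrational and at most $1/k$. Put
$$\theta=\min\Big\{\frac\alpha{2k},\frac{2s-\beta_0}2\Big\},$$
and fix a rational $\eta$ with $0<\eta\le\min\{\theta/2,\beta_0/10\}$. We consider $m\in1+\alpha+\frac\eta2\mathbb N_0$ with $M:=m+\eta<k$. Neither $m$ nor $M$ is an integer.

**Lemma 4.1.** *Let $\Phi$ have bounded derivatives of orders $2,\dots,k$. Let $a$ be a vector-valued function with $\|a\|_\alpha\le\Lambda_0$ and $\|a\|_m\le\Lambda_1$, where $\Lambda_0,\Lambda_1\ge1$. Then*
$$|\Delta_h^k\Phi(a)-\Phi'(a)\Delta_h^ka|\le C\Lambda_0^k\Lambda_1^{1-\theta}h^M .$$

*Proof.* Let $\pi(\tau)=\sum_{i\le k}\binom\tau i\Delta_h^ia(y)$ be Newton's interpolation polynomial. Then
$$\Delta_h^k\Phi(a)=\int_{[0,1]^k}(\Phi\circ\pi)^{(k)}(\tau_1+\dots+\tau_k)\,d\tau .$$
For $1\le j<k$, the number $\nu_j=jM/k$ lies in $[\alpha,m]$ and is less than $j$. So, on $[0,k]$ and for $i\ge j$,
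$$|\pi^{(i)}|\le Ch^{\nu_j}\|a\|_{\nu_j}\le Ch^{\nu_j}\Lambda_0\Lambda_1^{(\nu_j-\alpha)/(m-\alpha)}=:\omega_j .$$
Expand $(\Phi\circ\pi)^{(k)}$ by Faà di Bruno's formula. The term $\Phi'(\pi)\pi^{(k)}$ differs from $\Phi'(a)\Delta_h^ka$ by $O(\omega_1\omega_{k-1})$. Every other term is $O(\omega_{j_1}\cdots\omega_{j_l})$ with $l\ge2$ and $\sum j_i=k$. In all these products the power of $h$ is $M$, and the power of $\Lambda_1$ is at most $(M-2\alpha)/(m-\alpha)\le1-\theta$. ∎

**Lemma 4.2.** *Let $r_*=\rho^{1+2\varepsilon}$ and $0<q<2s$. Suppose that $E(0)=0$ and that $|D^lE|\le C_l\rho^{-N-(1+\varepsilon)l}$ in $B_{r_*}$ for all $l$. Suppose also that for each $\psi\in C_c^\infty(B_1)$,*
$$\int E(r\xi)\psi(\xi)\,d\xi\preceq r^q\qquad(r_*\le r\le r_0),$$
*with $C'$ independent of $\psi$. Then $DE(0)\preceq\rho^{q-1}$ and $L_0E(0)\preceq\rho^{q-2s}$.*

*Proof.* For large $l$, the derivatives of order $l$ of $E(r_*\cdot)$ are $O(\rho^{\varepsilon l-N})=O(\rho^2)$. Its Taylor polynomial of degree $l-1$ is determined by its integrals against finitely many test functions. Thus $\|E(r_*\cdot)\|_{C^2(B_1)}\preceq\rho^q$, which gives the first bound.

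Next write $K_0=\sum_r r^{-n-2s}\psi(\cdot/r)$, where $r=2^{-i}r_0$, $i\ge0$, and $\psi=(\chi-\chi(2\,\cdot))K$. A term with $r\ge r_*$ contributes $\preceq r^{q-2s}$ to $L_0E(0)$. Since $\psi$ is even, a term with $r<r_*$ contributes $\preceq r^{-2s}(r/r_*)^2\rho^q$. Summing gives the second bound. ∎

Put $b=u\circ X$, so that $w_t\circ X=-G_tb$, and let
$$R=\Delta_h^k(G_tb)-b\,\Delta_h^kG_t-G_t\,\Delta_h^kb .$$
For the time direction, "$F\in C^\nu$" refers to the variables $(x,t)$. For a spatial direction it refers to $x$ alone, uniformly in $t$, and is always true.

**Proposition 4.3.** *Assume $H(m)$ and $I(j)$, with $m<j\le k$.*

*(a) We have $\|b\|_m\preceq\rho^{\beta_0-1}$. If $F\in C^m$, then $\|\nabla_yG\|_m\preceq\rho^{-2s}$, and $\|G\|_M\le C\rho^{-2\eta}$ for small $\lambda$.*

*(b) If $j>M$, then at $z=X(y,\lambda)$,*
$$\mathcal AQ+\Delta_h^k(F\circ X)+R\preceq h^M\rho^{\beta_0-2s+\theta}.$$

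*(c) If $j>M$ and $F\in C^M$, then $H(m+\eta/2)$ holds.*

*Proof.* Let $\psi\in C_c^\infty(B_1)$ and $r_*\le r\le r_0$. The layer-cake formula gives
$$\int w(X+r\xi)\psi(\xi)\,d\xi=\int_0^{\lambda_1}\!\!\int\Phi(\xi',a)\,d\xi'd\mu,\tag{4.1}$$
where
$$\Phi(\xi',a)=\int_a^\infty\psi(\xi',\tau)\,d\tau,\qquad a=\frac{G(y+r(\xi',0),\mu)-G(y,\lambda)}r .$$
If $\mu^{(1+\varepsilon)/(1+\beta_0)}>Cr+\rho^{1-\varepsilon}$, then $a>1$ for all $y$, and the integrand vanishes. So only an interval of levels $\mu\preceq r^{1+\beta_0}$, independent of $y$, contributes. For these levels,
$$\|a\|_\alpha\preceq1,\qquad\|a\|_m\le C/r.\tag{4.2}$$
The first bound follows by writing $G=g+(G-g)$ and using $g\in C^{1,\alpha}$ and (3.1). The second is $H(m)$.

(a) By (4.1), (4.2) and the composition estimate, $\int S(r\xi)\psi\,d\xi\preceq h^mr^{\beta_0}$. By Lemma 3.1 we can apply Lemma 4.2 to $h^{-m}S$. This gives
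$$\Delta_h^k(Dw\circ X)\preceq h^m\rho^{\beta_0-1},\qquad\Delta_h^k(L_0w\circ X)\preceq h^m\rho^{\beta_0-2s}.$$
The first estimate contains the bound on $b$. If $F\in C^m$, then (3.2) gives $\|w_t\circ X\|_m\preceq\rho^{\beta_0-2s}$. Dividing by $b=\rho^{\beta_0+O(\varepsilon)}$ and using (3.1), we get $\|\nabla_yG\|_m\preceq\rho^{-2s}$. Hence $\|G\|_{m+1}\le C\rho^{-2}$ for small $\varepsilon$. Interpolation with $H(m)$ gives the last bound.

(b) Define
$$E(\xi)=S(\xi)-u(z+\xi)\big(Q(z)-Q(z+\xi)\big).$$
Apply $\Delta_h^k$ to (4.1) and use Lemma 4.1. The linear term is
$$\iint\psi(\xi',a)\,\frac{Q(y,\lambda)-Q(y+r(\xi',0),\mu)}r\,d\xi'd\mu=\int\psi(\xi)\,u(z+r\xi)\big(Q(z)-Q(z+r\xi)\big)\,d\xi,$$
by the substitution $\xi_n=a$, $d\mu=ru\,d\xi_n$. Therefore (4.2) gives
$$\int E(r\xi)\psi(\xi)\,d\xi\preceq h^Mr^{1+\beta_0}r^{\theta-1}=h^Mr^{\beta_0+\theta}.$$
By Lemmas 3.1 and 4.2, $\partial_nE(0)$ and $L_0E(0)$ are both $\preceq h^M\rho^{\beta_0-2s+\theta}$.

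Now use the identities
$$\begin{aligned}\Delta_h^kG_t&=Q_t+G_t\,\partial_nQ,\\ \Delta_h^kb&=-u\,\partial_nQ+\partial_nE(0),\\ \Delta_h^k(L_0w\circ X)&=-(\mathcal AQ-uQ_t)+L_0E(0),\end{aligned}$$
where $Q$ is differentiated in the variables $(x,t)$. The first two give
$$\Delta_h^k(w_t\circ X)=-uQ_t-R-G_t\,\partial_nE(0).$$
Compose (3.2) with $X$ and apply $\Delta_h^k$. Since $w\circ X=\lambda$ is constant in $y$, this proves (b).

(c) Apply Lemma 4.1 to the product of $G_t$ and $\rho^{-\beta_0}b$. By (3.1) and (a), $R\preceq h^M\rho^{\beta_0-2s(1-\theta)}$. Also
$$|Q|+|\Delta_h^k(F\circ X)|\le Ch^M\rho^{-2\eta},$$
by (a) for small $\lambda$ and by Lemma 3.1 for the remaining levels. For small $\varepsilon$, part (b) now gives $|\mathcal AQ|\le Ch^Mud^{-2s}$ near $\Gamma$. Lemma 3.2 applies to $Q/(Ch^M)$ and yields, for every small $\sigma>0$,
$$|\Delta_h^kG|\le C_\sigma h^M\lambda^{-\sigma}\quad\text{on }Y_1 .$$
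Take $\sigma=\eta/(4k)$. For $\lambda\ge h^{2k}$ the right side is at most $Ch^{m+\eta/2}$. For $\lambda<h^{2k}$ we have $|G(\cdot,\lambda)-G(\cdot,h^{2k})|\le Ch^k$, because $0\le G-g\le C\lambda^{1/2}$. This proves $H(m+\eta/2)$. ∎

**Proof of Theorem A.** In each spatial direction, start from $H(1+\alpha)$ and iterate (c) until $m>k-1$. The bound passes to $g$ as $\lambda\to0$. Since $k$ is arbitrary and the regular set is open, the theorem follows. ∎

## 5. Regularity in time

From now on the chosen direction is time. Say that $W(m)$ holds if, for some $N$ and some interval $J$ around $t_0$,
$$\Big\|\int w(x,\cdot)\psi(x)\,dx\Big\|_{C^m(J)}\le C\|\psi\|_{W^{N,1}}\quad\text{for all }\psi .$$
For integer $m$, the left side means the $W^{m,\infty}(J)$ norm. By (1.2), $W(1)$ holds.

**Lemma 5.1.** *$W(m)$ implies $I(\lfloor m\rfloor+1)$. It also implies that all $D^lF$ are uniformly $C^m$ in time, with the same convention for integer $m$.*

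*Proof.* The second claim holds because $K_1\in W^{N,1}$ for every $N$. For the first, use induction on $i\le\lfloor m\rfloor$ in
$$\partial_t^{i+1}D^lw=\partial_t^iD^lf-\partial_t^iD^lLw .$$
Near a point at distance $d$ from $\Gamma$, split $w=\zeta w+(1-\zeta)w$, where $\zeta(x)$ is a cutoff at a scale that is a small multiple of $d$. The first part is controlled by the induction hypothesis, using two more spatial derivatives. The second part pairs $w$ with $(1-\zeta)D^lK(x-\cdot)$, whose $W^{N,1}$ norm is $O(d^{-2s-N-l})$. ∎

**Proof of Theorem B.** Let $\Gamma_0=\Gamma\cap\{t=t_0\}$ and fix $k$. By compactness, the same $\alpha$ and $\eta$ work at all points of $\Gamma_0$.

*Claim.* Assume $W(m)$. Let $M\in(1,m+1]$ be noninteger, and suppose that $\|G\|_M\le C\lambda^{-1/2}$ near each point of $\Gamma_0$. Then $W(M)$ holds.

Take finitely many cutoffs $\zeta_i(x)$, supported in these neighbourhoods, with $\sum\zeta_i=1$ near $\Gamma_0$. In the corresponding coordinates,
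$$\int w\zeta_i\psi\,dx=\int_0^{\lambda_1}\!\!\int\Big(\int_{G(x',t,\lambda)}^\infty\zeta_i\psi\,dx_n\Big)dx'd\lambda .$$
This is $C^M$ in $t$ with the required bound, by the composition estimate and the integrability of $\lambda^{-1/2}$.

For $t$ near $t_0$, the rest of $w$ equals $w\zeta_+$, where $\zeta_+=(1-\sum\zeta_i)\mathbf 1_{\{w(\cdot,t_0)>0\}}$ is smooth and supported in $\{w(\cdot,t)>0\}$. Thus
$$\frac d{dt}\int w\zeta_+\psi=\int f\zeta_+\psi-\int wL(\zeta_+\psi).$$
The right side is $C^m$ in $t$, because $L$ maps $W^{N+2,1}$ to $W^{N,1}$. This proves the claim.

The claim and $H(1+\alpha)$ give $W(1+\alpha)$. Now suppose that $W(m)$ holds and that $H(m)$ holds at all points of $\Gamma_0$. Lemma 5.1, Proposition 4.3(a) and the claim give $W(m+\eta)$. Then Lemma 5.1 and Proposition 4.3(c) give $H(m+\eta/2)$ at all points of $\Gamma_0$.

Iterating, and using Theorem A, we find that $\Gamma$ is $C^{k-1}$ near $\Gamma_0$. Here $k$ is arbitrary, and the hypothesis persists for nearby times. Hence $\Gamma$ is smooth near time $t_0$. ∎

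**Proof of Theorem C(a).** We first prove $W(2)$. The function $v=w_t\ge0$ is continuous and solves $Pv=0$ where it is positive. Hence $P\Phi(v)\le0$ for smooth convex $\Phi$ vanishing near $0$, and in the limit $Pv\le0$ in distributions. By semiconvexity,
$$0\le v_t+C\le C-Lv .$$
Testing with a fixed bump function shows that the measure $v_t+C$ has mass at most $C|J'|$ on each set $B_1(x)\times J'$, for intervals $J'\subset J$. Summing over unit balls and using Sobolev's inequality gives $W(2)$. So $I(3)$ holds, and all $D^lF$ are $C^{1,1}$ in time.

Take $k=3$. Proposition 4.3(c) applies while $M<2$, and gives $H(m')$ for some $m'\in(1.9,2)$. Since $w_t\ge0$, we have $\beta_0\ge s$, so $\nu_*\le5/2$. We show that $H(m)$ implies $H(m+\eta/2)$ whenever $m\ge m'$ and $M<\nu_*$, provided $\eta$ is small. Since $\eta$ can be taken arbitrarily small, this and Theorem A prove the result.

*The preliminary bound.* Interpolate $H(m)$ with $\|G\|_3\le C\rho^{-N}$ from Lemma 3.1. This gives $\|G\|_M\le C\rho^{-2N\eta}$. We require $2N\eta\le\min(\theta,\sigma_0)$.

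*The term $R$.* We have $\|G_t\|_{m-1}\le C$. Proposition 4.3(a), applied at order $m'$, gives $\|G_t\|_{m'}\preceq\rho^{-2s}$. Since $M/3\le m-1$ and $2M/3\le(m-1+m')/2$, it follows that
$$\|G_t\|_{M/3}\le C,\qquad\|G_t\|_{2M/3}\preceq\rho^{-s}.$$
Interpolating (3.1) with $\|b\|_m\preceq\rho^{\beta_0-1}$ gives $\|b\|_{iM/3}\preceq\rho^{\beta_0-i/3}$ for $i=1,2$. The discrete Leibniz rule now yields
$$R\preceq h^M\big(\rho^{\beta_0-2/3}+\rho^{\beta_0-s-1/3}\big)\preceq h^M\rho^{\beta_0-2s+1/6}.$$

*The forcing term.* Fix $z=X(y,\lambda)$ and put $G_0=G(y,\lambda)$. Write
$$F(x',G,t)=F(x',G_0,t)+(G-G_0)F_1(G,t),$$
where $F_1$ is bounded in $C^{1,1}$. Since $M-1<2$, the Leibniz rule gives
$$\Delta_h^3(F\circ X)=(\Delta_h^3F)(z)+O\big(h^M(1+\|G\|_M)\big).$$
Moreover $\Delta_h^3F=B_t$, where $B=\int_0^h\Delta_h^2F(x,t+\tau)\,d\tau$ satisfies $|D^lB|\le C_lh^3$ and $|B_t|\le Ch^2$. Proposition 4.3(b) therefore gives
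$$|\mathcal AQ+B_t|\le Ch^Mud^{-2s}.$$

*A corrector.* Let $r=h^{1/2s}$. By mollifying an indicator function at scale $r$, choose $\omega$ with $\omega=0$ for $d\le r$, $\omega=1$ for $d\ge Cr$, and $|\nabla^l\omega|\le C_lr^{-l}$. Set $Q_1=\omega B/u$.

On a small cube we have $h^3r^{-\beta(y)}\le h^M$, since $M<\nu_*$. Thus $|Q_1|\le Ch^M$. Treating the regions $d\le2Cr$ and $d\ge2Cr$ separately, we find
$$|(\partial_t+L_0)(\omega B)-B_t|\le Ch^3(d+r)^{-2s}\le Ch^Md^{\beta-2s}.$$
By (3.2), $(\partial_t+L_0)u$ is bounded in $\Omega$. Hence $|\mathcal A(Q+Q_1)|\le Ch^Mud^{-2s}$. Apply Lemma 3.2 to $(Q+Q_1)/(Ch^M)$ and conclude as in Proposition 4.3(c). ∎

## 6. Proof of Theorem C(b)

It suffices to treat $n=1$, since we can add dummy variables. We construct two solutions $w^0,w^1$ that agree until a time $t_*$. At that time a new component of $\{w^1>0\}$ appears, at a positive distance from a common regular point. We show that the two free boundaries then separate at rate at least $(t-t_*)^{\nu_*}$ near that point.

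We use the product formula
$$P(\zeta V)=\zeta PV+VP\zeta-\int(\zeta(x+\xi)-\zeta(x))(V(x+\xi)-V(x))K(\xi)\,d\xi.\tag{6.1}$$
In particular, if $PV=0$ at $(x,t)$ and a spatial cutoff $\chi_1$ equals $1$ near $x$, then
$$P(\chi_1V)(x,t)=\int(1-\chi_1(\xi))V(\xi,t)K(x-\xi)\,d\xi.\tag{6.2}$$

**Step 1: a regular point.** Take $0\le\varphi^0\in C_c^\infty(\mathbb R)$, not identically zero, with corresponding $U^0,w^0,f^0$. For $t>0$ we have $0<U^0\le\max\varphi^0$, so the contact set is compact and nonempty. Its right endpoint $g^0(t)$ is nonincreasing.

Fix $x_2$ to the right of $\operatorname{supp}\varphi^0$. The set $\{t:w^0_t(x_2,t)>0\}$ is open and nonempty, so it contains a time $t_*$ at which $g^0$ is differentiable. Put $x_*=g^0(t_*)$ and
$$\ell=x-x_*-\kappa(t_*-t),\qquad\kappa>|(g^0)'(t_*)|.$$
For $t\le t_*$ close to $t_*$, we have $w^0>0$ where $\ell>0$.

By the formula for powers, there is $q\in(s,1)$ such that $P\ell_+^q\le0$ for small $\ell>0$. Let $\zeta$ be a cutoff with small support around $(x_*,t_*)$. By (6.1), $P(\zeta\ell_+^q)\le C$ on $\{\ell>0,\ \zeta>0,\ t\le t_*\}$. On the same set $P(\chi_1w_t^0)\ge c>0$, by (6.2) with $\chi_1=0$ near $x_2$. The maximum principle gives $w_t^0\ge c\,\zeta\ell_+^q$ for $t\le t_*$.

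Integrating in time, $w^0(x_*+r,t_*)\ge cr^{1+q}$. By (1.3), the point $p=(x_*,t_*)$ is regular.

**Step 2: a second obstacle.** Choose an interval $E$ slightly to the left of $x_*$ that stays in the contact set until slightly after $t_*$. On $E$ the function $\mu=Lw^0-f^0$ is nonnegative, smooth in $x$, and nonincreasing in $t$. Near $t_*$,
$$-C\le\mu_t=-\int w^0_t(x+\xi,t)K(\xi)\,d\xi\le-c .$$
In particular $\mu_*:=\mu(\cdot,t_*)>0$.

Choose $\chi_0\in C_c^\infty(E)$ with $\chi_0\le1$, $\chi_0=1$ on a subinterval $E'$, and $\int\chi_0\mu_*=0$. Because of the zero mean, $|\xi|^{-2s}\widehat{\chi_0\mu_*}$ is integrable, and it is rapidly decreasing. Therefore
$$\varphi^1=\varphi^0-L^{-1}(\chi_0\mu_*)\in C_b^\infty,\qquad f^1=f^0+\chi_0\mu_* .$$
Let $w^1$ solve $\min\{Pw^1-f^1,w^1\}=0$ with zero initial data. For $t\le t_*$ we have $\mu\ge\chi_0\mu_*$ on $E$, so $w^0$ solves the same problem. Hence $w^1=w^0$ for $t\le t_*$. By (1.3), $p$ is also regular for $w^1$. Its free boundary $g^1$ agrees with $g^0$ for $t\le t_*$, so the exponent $\beta_0=\beta(p)$ is the same.

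Put $Z=w^1-w^0$. For $t$ slightly larger than $t_*$, the function $w^0$ is a subsolution of the new problem and $w^0+C(t-t_*)^2$ is a supersolution. Thus $0\le Z\le C(t-t_*)^2$. On $E'$ we have $PZ\ge\mu_*-\mu\ge c(t-t_*)$. Testing with a nonnegative bump function in $E'$ and integrating in time gives
$$\int_{E'}Z(x,t)\,dx\ge c(t-t_*)^2.\tag{6.3}$$

**Step 3: separation.** Let $\tau>0$ be small and $r=\tau^{1/2s}$. Let $\zeta$ be a cutoff at parabolic scale $r$, supported in
$$\{|x-g^0(t_*+\tau)|<2r,\ |t-t_*-\tau|<\tau/2\},$$
with $\zeta=1$ when $t=t_*+\tau$ and $|x-g^0(t)|\le r$. On its support, the exponents $\beta$ of both solutions equal $\beta_0+O(\tau^{\alpha_0})$. So for distances at least $\tau^3$ we may replace them by $\beta_0$, at the cost of a constant.

We use $u=\partial_xw^0$ as a barrier. By (2.3), $|u(x+\xi,t)-u(x,t)|\le C|\xi|^{\beta(t)}$ near $p$. Also $Pu=(f^0)'$ is bounded in $\{w^0>0\}$. By (6.1),
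$$P(\zeta u)\le Cr^{\beta_0-2s}\quad\text{on }\{w^0>0,\ \zeta>0\}.$$
On this set $PZ=0$. Hence (6.2) and (6.3), with $\chi_1=0$ on $E'$, give $P(\chi_1Z)\ge c\tau^2$ there. The maximum principle yields
$$Z\ge c\,\tau^2r^{2s-\beta_0}\zeta u=c\,\tau^{\nu_*}\zeta u .$$

Let $a=(g^0-g^1)(t_*+\tau)\ge0$ and $d=\max(a,\tau^3)$. Since $a=O(\tau^{1+\alpha_0})$, we have $d\le r$. At the point $(g^0(t_*+\tau)+d,\ t_*+\tau)$, (2.3) gives
$$c\,\tau^{\nu_*}d^{\beta_0}\le Z\le w^1\le C(d+a)^{1+\beta_0}\le Cd^{1+\beta_0}.$$
Thus $d\ge c\tau^{\nu_*}$. Since $\nu_*<3$, we conclude that for small $\tau>0$
$$(g^0-g^1)(t_*+\tau)\ge c\,\tau^{\nu_*}.$$

On the other hand, $g^0-g^1$ vanishes for $t\le t_*$. If both functions were $C^\nu$ near $t_*$ for some $\nu>\nu_*$, their difference would be $O(\tau^\nu)$, a contradiction. Hence at least one of $\varphi^0,\varphi^1$ has the required property. ∎
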